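# A power saving in Stewart's theorem on the largest prime factor of $a^n-b^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for fixed integers $a>b>0$ and all large $n$, the number $a^n-b^n$ has a prime factor exceeding $n^{1+1/300}$. The best earlier bound was of the form $n^{1+o(1)}$. We obtain a bound $n^{1+\delta}$ also for Lucas and Lehmer numbers, for the orders $\#A(\mathbb F_{q^n})$ of an abelian variety of any dimension, and for $\gamma^n-1$ with $\gamma$ algebraic of any degree. The main step is a power saving in the dependence on $p$ in the estimate for $p$-adic linear forms in logarithms. It uses the $S$-units of an auxiliary field of degree $\asymp\log p$ in a Golod–Shafarevich tower.

## 1. Introduction

Let $P(N)$ denote the largest prime factor of $N$. Erdős conjectured in 1965 that $P(2^n-1)/n\to\infty$. Stewart [St1] proved this by showing that, for large $n$,

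$$P(u_n)>n\exp\Big(\frac{\log n}{104\log\log n}\Big),\tag{1}$$

where $u_n$ is $a^n-b^n$ or the $n$th term of a Lucas or Lehmer sequence. With other constants in place of $1/104$, this bound was made uniform and explicit by Bilu, Gun and Hong [BGH]. It was extended to $\#E(\mathbb F_{q^n})$, for an elliptic curve $E$, by Bilu, Hong and Luca [BHL], and to $\gamma^n-1$, for quadratic $\gamma$, by Hong [Ho].

All these bounds are $n^{1+o(1)}$, and to my knowledge they are the best known (see [Xi] for a recent account). For general $\gamma$ of degree at least $3$, I know of no earlier proof even of the analogue of Erdős's conjecture. The $abc$ conjecture would give $P(a^n-b^n)>n^{2-\varepsilon}$ [MW].

We gain a fixed power of $n$ unconditionally, in every degree. A prime $\mathfrak p$ of $\mathbb Q(\gamma)$ is a *primitive divisor* of $\gamma^n-1$ if $\gamma$ is a $\mathfrak p$-unit of order exactly $n$ modulo $\mathfrak p$.

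**Theorem 1.** *Let $\gamma\neq0$ be an algebraic number of degree $D$, not a root of unity. There is $\delta>0$, depending only on $\mathbb Q(\gamma)$, such that for all $n\ge n_0(\gamma)$ the number $\gamma^n-1$ has a primitive divisor lying above a rational prime*
$$p>n^{1+\delta}.$$
*If no power $\gamma^j$ with $j\ge1$ is conjugate to its inverse, one can take $\delta=1/(300D)$.*

**Corollary 2.** *In each of the following cases the inequality holds for all sufficiently large $n$.*

1. *For integers $a>b>0$, we have $P(a^n-b^n)>n^{1+1/300}$.*
2. *For an abelian variety $A/\mathbb F_q$ of dimension $g\ge1$, we have $P(\#A(\mathbb F_{q^n}))>n^{1+1/(600g)}$.*
3. *For a Lucas or Lehmer sequence with roots $\alpha,\beta$, we have $P(u_n)>n^{1+\delta}$.*
4. *For a non-degenerate binary recurrence of integers $u_n=a\alpha^n+b\beta^n$, we have $P(u_n)>n^{1/2+\delta}$.*

*In parts 3 and 4, $\delta>0$ depends only on $\mathbb Q(\alpha/\beta)$.*

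The previous bound in part 4 was $n^{1/2}\exp(\log n/(104\log\log n))$ [St2].

These results come from new estimates for $p$-adic logarithmic forms. Let $h$ be the absolute logarithmic height. For non-zero algebraic numbers $\alpha_1,\dots,\alpha_m$ and integers $b_1,\dots,b_m$, put

$$\xi=\prod_i\alpha_i^{b_i},\qquad A_i=\max(1,h(\alpha_i)),\qquad \Omega=\prod_iA_i,\qquad B=\max(3,|b_1|,\dots,|b_m|).$$

We always assume $\xi\ne1$.

**Theorem 3.** *Let $K$ be a number field of degree $D$, and let $\mathfrak p$ be a prime of $K$ with $\mathrm N\mathfrak p\ge C(m,D)$. If $\alpha_1,\dots,\alpha_m\in K$ are $\mathfrak p$-units, then*
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le(\mathrm N\mathfrak p)^{1-1/(149D)}\,\Omega\,(\log B\Omega)^3 .$$

In particular, $\operatorname{ord}_p(a^{p-1}-1)<p^{149/150}$ for fixed $a\ge2$ and large $p$. The previous bound was $p\exp(-\log p/(52\log\log p))\log a$ [St1]. Yu's general estimates [Yu1, Yu2] contain the full factor $\mathrm N\mathfrak p$, up to powers of $\log \mathrm N\mathfrak p$. They are linear in $\log B$, so Theorem 3 improves on them when $\log B\Omega$ is below a small power of $\mathrm N\mathfrak p$.

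For inert primes we need a variant with $p$ in place of $\mathrm N\mathfrak p=p^2$.

**Theorem 4.** *Let $K/K^+$ be a quadratic extension of number fields. There is $\eta=\eta(K)>0$ with the following property. Let $\mathfrak p$ be a prime of $K$ of norm $p^2$ lying above a prime of $K^+$ of norm $p$, where $p\ge C(m,K)$ is a rational prime. If $\alpha_1,\dots,\alpha_m\in K$ have norm $1$ over $K^+$, then*
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le p^{1-\eta}\,\Omega\,(\log B\Omega)^3 .$$

All constants are effective. The numerical exponents have not been optimized.

### The method

Stewart's idea in [St1] is to inflate the linear form with $k$ small primes. Yu's theorem then multiplies the factor $p$ by about $(Ck\log k/\log p)^k$. Here $\log k$ is the height of a typical auxiliary prime, and it is the source of the $\log\log n$ in (1).

We inflate instead with the $S$-units of a field that has bounded root discriminant and degree $\asymp k$, and in which $p$ splits completely. This group has regulator at most $C^k$. The factor becomes $(Ck/\log p)^k$, which is a negative power of $p$ when $k$ is a small multiple of $\log p$.

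The standard estimates involve the product of the heights of generators and a factor like $(\text{degree})^k$, which would destroy this gain. In Section 3 we therefore prove an estimate that depends only on the density of the auxiliary group. Its proof is a version of Baker's method with Kummer descent, in the tradition of [Wa, Ma, Yu1, Yu2].

Towers with prescribed split primes are well known; see [HMR]. The idea of using them to turn a gain $\exp(c\log x/\log\log x)$ into a power of $x$ comes from OpenAI's disproof of the unit distance conjecture, as presented in [A+]. Unit lattices of such towers were used for the sum-product problem in [BSSZ].

## 2. Preliminaries

For a place $w$ of a number field $L$, let $\|x\|_w$ be $|x|$, $|x|^2$ or $(\mathrm N\mathfrak q)^{-\operatorname{ord}_{\mathfrak q}x}$, according as $w$ is real, complex or a prime $\mathfrak q$. For a finite non-empty set $X\subset L^*$, define

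$$\mathcal H_L(X)=\max_{\epsilon=\pm1}\ \sum_w\log\max_{x\in X}\|x^{\epsilon}\|_w .$$

This quantity is monotone in $X$. By the product formula it is unchanged when $X$ is multiplied by an element of $L^*$. It is multiplied by $[L':L]$ on passing to an extension $L'$. We also have

$$\mathcal H_L(XY)\le\mathcal H_L(X)+\mathcal H_L(Y),\qquad \mathcal H_L(\{x^s:x\in X\})=|s|\,\mathcal H_L(X),$$

and $\mathcal H_L(\{1,x,\dots,x^j\})=j[L:\mathbb Q]h(x)$.

**Definition.** A finitely generated group $U\subset L^*$ of rank $k\ge1$ is *$\rho$-rich in $L$* if, for every $H>0$, there is a finite set $Y\subset U$ with
$$\mathcal H_L(Y)\le H,\qquad |Y|\ge\Big(\frac{H}{\rho k}\Big)^k .$$

We use Siegel's lemma in the following form, which follows from [BG, Theorem 2.9.19].

**Lemma 5.** *Consider $M$ linear forms in $M'\ge2dM$ variables, with coefficients in a number field of degree $d$. Suppose each non-zero form has absolute logarithmic projective height at most $a$, where $a\ge0$. Then the forms have a common zero $c\in\mathbb Z^{M'}\setminus\{0\}$ with $\log\max|c_i|\le a+\frac12\log M'$.*

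We also need an approximate Schwarz lemma.

**Lemma 6.** *Let $v$ be a valuation on a finite extension of $\mathbb Q_p$. Let $f(z)=\sum a_nz^n$ satisfy $v(a_n)\ge\theta n$ for all $n$, where $\theta>0$. Let $z_1,\dots,z_Z$ be integers, not necessarily distinct. Let $\nu\ge v(p)/(p-1)$ be such that $v(z_i-z_j)\le\nu$ whenever $z_i\ne z_j$. Suppose that*
$$v(f^{(i)}(s))\ge(\nu+\theta)Z$$
*whenever $s$ occurs more than $i$ times among $z_1,\dots,z_Z$. Then $v(f(z))\ge\theta Z$ for all $z\in\mathbb Z_p$.*

*Proof.* Every divided difference of $f$ on $i+1$ of the nodes has valuation at least $(\nu+\theta)Z-\nu i$. Indeed, if these nodes all equal $s$, the divided difference is $f^{(i)}(s)/i!$, and $v(i!)\le\nu i$. Otherwise the claim follows by induction from the usual recursion, applied to two distinct nodes.

Now use Newton's formula
$$f(z)=\sum_{i=0}^{Z-1}f[z_1,\dots,z_{i+1}]\prod_{j\le i}(z-z_j)+f[z_1,\dots,z_Z,z]\prod_{j\le Z}(z-z_j).$$
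Each term of the sum has valuation at least $\theta Z$. The last divided difference is a convergent $\mathbb Z_p$-linear combination of the $a_n$ with $n\ge Z$, so it too has valuation at least $\theta Z$. ∎

## 3. Logarithmic forms with a rich auxiliary group

**Proposition 7.** *Given $m,D\ge1$, there is $k_0(m,D)$ with the following property. Let $L$ be a number field of degree $d$. Let $\mathfrak P$ be a prime of $L$ above $p$ with $[L_{\mathfrak P}:\mathbb Q_p]\le D$, and put $\mathcal L=\log\mathrm N\mathfrak P$. Let $U$ be $\rho$-rich in $L$, of rank $k$, where*
$$\rho\ge1,\qquad k\ge k_0,\qquad d\le\mathcal L,\qquad 1.4e\rho k\le\mathcal L .$$
*Let $\alpha_1,\dots,\alpha_m\in L^*$. Suppose that $\Gamma=\langle U,\alpha_1,\dots,\alpha_m\rangle$ consists of $\mathfrak P$-units, and that its image in the residue field has order at most $I$, where $(\mathrm N\mathfrak P)^{1/2}\le I\le\mathrm N\mathfrak P$. Then*
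$$\operatorname{ord}_{\mathfrak P}(\xi-1)\le I\,\Big(\frac{1.4e\rho k}{\mathcal L}\Big)^k\mathcal L^{2m+12}\,\Omega\,(\log B\Omega)^3 .$$

*Proof.* Implied constants depend only on $m$ and $D$. We take $k_0$ large. Then $\mathcal L\ge k$ and $p\ge e^{\mathcal L/D}$ are large too.

Write $v=\operatorname{ord}_{\mathfrak P}$ and $N=v(\xi-1)$. We may assume $N\ge1$. Since $v(p)\le D$ and $p$ is large, we have $v(a)\le\log|a|$ for non-zero integers $a$. For the same reason, the principal units of $L_{\mathfrak P}$ form a torsion-free group on which the $p$-adic logarithm satisfies $v(\log_px)=v(x-1)$. For a principal unit $x$ and $z\in\mathbb Z_p$, put $x^z=\exp(z\log_px)$.

**Step 1. A lattice.** Let
$$G=\{x\in L^*: v(x-1)\ge1,\ \ x^j\in\Gamma\text{ for some }j\ge1\}.$$
This group lies in a group of $S$-units of $L$, so it is finitely generated. It is free, it contains $\xi$, and its rank $r$ equals that of $\Gamma$. Thus $k\le r\le k+m$.

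For $x\in G\setminus\{1\}$ we have $\mathcal L\le d\,h(x-1)\le d\log2+d\,h(x)$. Since $d\le\mathcal L$, this gives
$$d\,h(x)\ge1.\tag{2}$$

The function $d\,h(x)=\frac12\sum_w\big|\log\|x\|_w\big|$ extends to a norm on $G\otimes\mathbb R$. By John's theorem there is a Euclidean norm $|\cdot|$ lying between this norm and $\sqrt r$ times it. An LLL-reduced basis $g_1,\dots,g_r$ of $G$ satisfies $\prod|g_i|\le2^{r(r-1)/4}\operatorname{covol}G$. By Cramer's rule, Hadamard's inequality and (2), the coordinates of $x=\prod g_i^{x_i}$ satisfy
$$|x_i|\le2^{r^2}d\,h(x).\tag{3}$$

Number the basis so that the coordinate $\xi_r$ of $\xi$ is non-zero. Define integer-valued linear forms on $G$ by
$$\lambda_i(x)=\xi_rx_i-\xi_ix_r\qquad(1\le i\le r-1).$$
Then
$$\log_px=\psi(x)+\frac{x_r}{\xi_r}\log_p\xi,\qquad\text{where}\quad \psi(x)=\sum_{i<r}\lambda_i(x)\frac{\log_pg_i}{\xi_r}.\tag{4}$$

**Step 2. Parameters.** Put
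$$W=\log B\Omega,\qquad S=2\lceil W\mathcal L^4\rceil,\qquad H=I\,\mathcal L^{2m+3}S\,\Omega\Big(\frac{0.7e\rho k}{\mathcal L}\Big)^k,$$
$$Q=SH,\qquad T=\Big\lfloor\frac{0.7kH}{\mathcal L}\Big\rfloor-r,\qquad \Lambda=2\cdot4^{r^2}dmB\Omega H .$$

The inequality $(yk)^k\ge e^{-1/(ey)}$, valid for $y>0$, shows that the last factor of $H$ is at least $e^{-\mathcal L/5}$. Hence
$$H\ge e^{0.3\mathcal L},\qquad r\le T\le H,\qquad \log Q\ll\mathcal L+W,\qquad \log\Lambda\ll W\mathcal L^2 .$$
In particular,
$$4d\log\Lambda\le S.\tag{5}$$

We have $h(\xi)\le mB\Omega$, so (3) gives $|\xi_r|\le\Lambda$. It also shows that at most $\Lambda^r$ elements $x\in G$ have $d\,h(x)\le H$, and that all of them satisfy $|\lambda_i(x)|\le\Lambda$.

Set
$$H_j=2^{-j}H,\qquad S_j=2^jS,\qquad T_0=T,\qquad T_{j+1}=T_j-\Big\lfloor\frac{0.349\,kH_j}{\mathcal L}\Big\rfloor-r .$$
Let $J$ be the least integer with $H_J<1$. Since $J\ll\log H$ and $H\ge e^{0.3\mathcal L}$,
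$$T_J\ge0.002\,kH/\mathcal L-1-r(J+1)\ge0 .$$

Finally put
$$Z^*=\lceil2^{r+2}Q/\mathcal L\rceil,\qquad R=Z^*\mathcal L,\qquad \nu=\log2R,\qquad\theta=0.999 .$$
Then
$$\log\Lambda+(\nu+1)Z^*\ll2^kWQ\ll I\Big(\frac{1.4e\rho k}{\mathcal L}\Big)^k\mathcal L^{2m+11}\,\Omega\,W^3 .$$
It therefore suffices to derive a contradiction from the assumption
$$N\ge\log\Lambda+(\nu+1)Z^*.\tag{6}$$

A *system of level $j$* is a finite set $X\subset G$ containing $1$, together with non-zero integers $c_x$ for $x\in X$, such that:

* **(a)** $\mathcal H_L(X)\le H_j$;
* **(b)** $d\log\big(\Lambda^T\sum_x|c_x|\big)\le2Q$;
* **(c)** the functions
$$f_\tau(z)=\sum_{x\in X}c_x\lambda(x)^\tau x^z,\qquad \lambda(x)^\tau=\prod_{i<r}\lambda_i(x)^{\tau_i},\qquad\tau\in\mathbb Z_{\ge0}^{r-1},$$
vanish at all odd integers $s$ with $|s|\le S_j$, whenever $|\tau|=\sum\tau_i\le T_j$.

There is no system of level $J$. Indeed, (a) and (2) would force $X=\{1\}$, and then $f_0=c_1\ne0$ contradicts (c). We now construct systems of all levels $0,1,\dots,J$.

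**Step 3. A system of level $0$.** Renumber so that $\alpha_1,\dots,\alpha_{r-k}$ are multiplicatively independent modulo $U$. By richness there is $Y\subset U$ with $\mathcal H_L(Y)\le(1-1/k)H$ and $|Y|\ge\frac14(H/\rho k)^k$. The products
$$y\prod_{i\le r-k}\alpha_i^{j_i},\qquad y\in Y,\quad 0\le j_i\le\frac{H}{kmdA_i},$$
are distinct and form a set with $\mathcal H_L\le H$. Keep those in a most popular residue class modulo $\mathfrak P$, and divide by one of them. This gives $X\subset G$ with $1\in X$, $\mathcal H_L(X)\le H$ and
$$\frac{H^r}{4I(\rho k)^k(kmd)^m\Omega}\le|X|\le\Lambda^r .$$

Condition (c) consists of $M=S\binom{T+r-1}{r-1}$ linear equations in the $c_x$. Since $0.7k\le\mathcal L$ and $(r-1)!\ge(k-1)!\ge k^{k-1}e^{-k}$,
$$M\le\frac{S}{(r-1)!}\Big(\frac{0.7kH}{\mathcal L}\Big)^{r-1}\le2S\mathcal L\Big(\frac{0.7e}{\mathcal L}\Big)^kH^{r-1}.$$
By the choice of $H$,
$$\frac{|X|}{M}\ge\frac{\mathcal L^{2m+2}}{8(kmd)^m}\ge\frac{\mathcal L^2}{8m^m}\ge2d .$$

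Each non-zero equation has absolute logarithmic projective height at most $Q/d+T\log\Lambda$. Lemma 5 gives a non-zero integer solution with
$$d\log\Big(\Lambda^T\sum|c_x|\Big)\le Q+2dT\log\Lambda+\tfrac32dr\log\Lambda\le2Q,$$
where the last inequality uses (5) and $r\le T\le H$.

Discard the $x$ with $c_x=0$, and divide the remaining set by one of its elements. This preserves (a) and (b). It preserves (c) because the space of polynomials in $\lambda$ of degree at most $T$ is translation invariant. We have a system of level $0$.

**Step 4. Extrapolation.** Suppose we have a system of level $j<J$, so that $H_j\ge1$. Let $|\tau|\le T_j$ and $s\in\mathbb Z$. The elements of $X$ are $\mathfrak P$-units, so the product formula together with (a) and (b) gives
$$f_\tau(s)\ne0\quad\Longrightarrow\quad v(f_\tau(s))\,\mathcal L\le2Q+|s|H_j.\tag{7}$$

For $0\le t\le T_j$ define
$$\mathcal Z_t=\{s\in\mathbb Z:\ |s|\le R,\ f_\tau(s)=0\text{ for all }|\tau|\le t\},\qquad Z_t=\sum_{u=t}^{T_j}|\mathcal Z_u| .$$
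The sets $\mathcal Z_t$ grow as $t$ decreases. Each has at least $S_j$ elements, by (c) and $S_j\le Q\le R$.

We claim that
$$v(f_\tau(z))\ge\theta\min(Z_t,Z^*)\qquad(|\tau|\le t,\ z\in\mathbb Z_p).\tag{8}$$
The $n$th Taylor coefficient of $f_\tau$ has valuation at least $n-v(n!)\ge\theta n$. Suppose $s\in\mathcal Z_{t+i}$. Since $\psi$ is a linear form in $\lambda_1,\dots,\lambda_{r-1}$, we have
$$\sum_xc_x\lambda(x)^\tau\psi(x)^ix^s=0.$$
By (4) and (6), $v(\log_px-\psi(x))\ge(\nu+1)Z^*$. In particular $\psi(x)$ is integral, and so
$$v\big(f_\tau^{(i)}(s)\big)=v\Big(\sum_xc_x\lambda(x)^\tau\big((\log_px)^i-\psi(x)^i\big)x^s\Big)\ge(\nu+1)Z^* .$$
List each integer $s$ once for every $u\in[t,T_j]$ with $s\in\mathcal Z_u$. Lemma 6, applied to $\min(Z_t,Z^*)$ entries of this list, proves (8).

Next we show that
$$Z_{T_{j+1}}\ge Z^*.\tag{9}$$
Suppose not. Put $\mu=H_j/\mathcal L$ and $t_0=T_j-\lfloor\sqrt k\,\mu\rfloor$. For $T_{j+1}\le t\le t_0$ we then have
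$$\sqrt k\,Q/\mathcal L=\sqrt k\,\mu S_j\le Z_t<Z^* .$$
By (7) and (8), the set $\mathcal Z_t$ contains every integer $s$ with $2Q+|s|H_j<\theta Z_t\mathcal L$. (Such $s$ satisfy $|s|\le R$, because $H_j\ge1$.) Hence
$$|\mathcal Z_t|\ge\frac{2\theta Z_t\mathcal L-4Q}{H_j}-1\ge\Big(2\theta-\frac5{\sqrt k}\Big)\frac{Z_t}\mu\ge\frac{1.995\,Z_t}{\mu}.$$
For $T_{j+1}<t\le t_0$ it follows that
$$Z_{t-1}\ge Z_t\Big(1+\frac{1.995}\mu\Big)\ge Z_t\exp\Big(\frac1{1+\mu/1.995}\Big).$$
Since $(\log2)/1.995<0.3475$, $r\le k+m$ and $k$ is large,
$$t_0-T_{j+1}\ge(0.349k-\sqrt k)\mu+r-1\ge r(\log2)\Big(1+\frac\mu{1.995}\Big).$$
Therefore $Z_{T_{j+1}}\ge2^r\sqrt k\,Q/\mathcal L\ge Z^*$. This contradiction proves (9).

**Step 5. Descent.** Let $L'=L(g_1^{1/2},\dots,g_r^{1/2})\subset L_{\mathfrak P}$, so that $[L':L]\le2^r$. Let $|\tau|\le T_{j+1}$, and let $s$ be odd with $|s|\le S_{j+1}$. Then $f_\tau(s/2)\in L'$. If this number were non-zero, the product formula in $L'$ would give, as in (7),
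$$v(f_\tau(s/2))\,\mathcal L\le2^r\big(2Q+\tfrac12|s|H_j\big)\le3\cdot2^rQ<\theta Z^*\mathcal L .$$
This contradicts (8) and (9). So $f_\tau(s/2)=0$.

Take the trace of this equation from $L'$ to $L$. If $x^{1/2}\notin L$, then $x^{s/2}$ has trace zero, because $s$ is odd. If $x^{1/2}\in L$, then $x^{1/2}\in G$ by the definition of $G$. Put
$$X'=\{y\in G:y^2\in X\},\qquad c'_y=c_{y^2}.$$
Since $\lambda(y^2)=2\lambda(y)$, we obtain
$$\sum_{y\in X'}c'_y\lambda(y)^\tau y^s=0 .$$
Moreover $1\in X'$, $\mathcal H_L(X')\le H_j/2$, and (b) still holds. This is a system of level $j+1$.

By induction there is a system of level $J$, which is impossible. Hence (6) is false. ∎

## 4. Rich groups from towers

### 4.1. The auxiliary fields

Write $\Delta_L$ for the absolute value of the discriminant of $L$. Let $\Sigma$ be the set of primes between $400$ and $10^4$. It has $1229-78=1151$ elements.

**Lemma 8.** *Let $p,\ell_0>10^4$ be primes and let $d_0$ be a power of $2$. There is a totally real Galois field $F$ of degree $d_0$ such that:*

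* *$\log\Delta_F\le408\,d_0$;*
* *$p$ splits completely in $F$;*
* *every prime in $\Sigma\cup\{\ell_0\}$ is unramified in $F$, with residue degree at most $2$.*

*Proof.* Let $\mathcal G$ be the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside the $77$ odd primes below $400$. The quadratic subfields of this extension are the fields $\mathbb Q(\sqrt a)$, where $a>1$ is a squarefree product of these primes and $a\equiv1\pmod4$. So $\mathcal G$ has generator rank $76$.

By Shafarevich's bound, the relation rank of $\mathcal G$ exceeds its generator rank by at most $1$. See [NSW, §10.7]; the same groups are used in [A+].

Impose as further relations a Frobenius element at $p$, and the square of a Frobenius element at each prime of $\Sigma\cup\{\ell_0\}$. Squares lie in the Frattini subgroup, so the quotient has generator rank at least $75$. Its relation rank is at most
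$$77+1+1152=1230<75^2/4 .$$
By the Golod–Shafarevich theorem the quotient is infinite. It therefore has an open normal subgroup of index $d_0$. Let $F$ be the corresponding field.

The splitting conditions hold by construction. All ramification in $F$ is tame, so $d_0^{-1}\log\Delta_F\le\sum_{\ell<400}\log\ell<408$. Here we used $\sum_{\ell\le x}\log\ell<1.02x$, the sum being over primes [RS]. ∎

The bound for $\Delta_F$ is independent of $p$, which is essential below.

### 4.2. Regulators

Let $V$ be a finite set of places of $L$ containing the infinite ones, and let $\mathcal O_V^*$ be the group of $V$-units. The map $\operatorname{Log}u=(\log\|u\|_w)_{w\in V}$ sends $\mathcal O_V^*$ onto a lattice in the hyperplane $\mathbb R^V_0=\{y:\sum y_w=0\}$.

Let $R_V$ be the covolume of this lattice for the measure obtained by deleting one coordinate. Its Euclidean covolume is $\sqrt{|V|}\,R_V$. Let $h_L$, $R_L$ and $w_L$ be the class number, the regulator and the number of roots of unity of $L$. We use the estimates

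$$R_L\prod_{\mathfrak q\in V}\log\mathrm N\mathfrak q\le R_V\le h_LR_L\prod_{\mathfrak q\in V}\log\mathrm N\mathfrak q,\qquad R_L>\frac15,\tag{10}$$

$$h_LR_L\le w_L2^{-d}\sqrt{\Delta_L}\,\Big(\frac{e\log\Delta_L}{2(d-1)}\Big)^{d-1}\qquad(d=[L:\mathbb Q]\ge2).\tag{11}$$

The products in (10) run over the finite places of $V$; see [BuGy, Lemma 3] and [Fr]. Inequality (11) follows from the class number formula, since its last factor is Louboutin's upper bound for the residue of $\zeta_L$ at $1$ [Lo].

We also use Blichfeldt's principle: some translate of a bounded measurable set contains at least (volume)/(covolume) points of a given lattice.

### 4.3. Proof of Theorem 3

Put $\mathcal L=\log\mathrm N\mathfrak p$ and $A=\mathcal L/(51.5D)$. We may assume that $A$ is large and that the rational prime $p$ below $\mathfrak p$ exceeds $10^4$. Choose a power of two $d_0\ge2$ such that
$$k+1:=576.5\,d_0\in(A/4,\,A/2].$$

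Take $F$ of degree $d_0$ from Lemma 8, with any $\ell_0$. Embed $F$ in $\mathbb Q_p$, and let $L=KF\subset K_{\mathfrak p}$. This inclusion defines a prime $\mathfrak P$ of $L$ with $L_{\mathfrak P}=K_{\mathfrak p}$. We have $[L:\mathbb Q]\le Dd_0\le\mathcal L$.

Let $V$ consist of the $d_0$ real places of $F$, together with exactly $d_0/2$ primes above each $\ell\in\Sigma$. Then $|V|=k+1$, and $U=\mathcal O_V^*\subset F^*$ is a group of $\mathfrak P$-units of rank $k$. By (10) and (11),
$$R_V\le e^{204d_0}(204e)^{d_0-1}(2\log10^4)^{575.5d_0}\le\big(18.43\,e^{211/576.5}\big)^{k+1}\le26.6^{k+1}.$$

Given $H>0$, put $a=H/(D(k+1))$. Consider the sections of the cube $[-a,a]^V$ by the hyperplanes $\sum y_w=t$, for $|t|\le(k+1)a$. Their measures integrate to $(2a)^{k+1}$, and by the Brunn–Minkowski inequality the central section is the largest. So the central section has measure at least $(2a)^k/(k+1)$.

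By Blichfeldt's principle, a translate of this section inside $\mathbb R^V_0$ contains $\operatorname{Log}Y$ for a set $Y\subset U$ with
$$|Y|\ge\frac{(2a)^k}{(k+1)\,26.6^{k+1}}\ge\Big(\frac H{13.5Dk}\Big)^k .$$
The last inequality holds because $k$ is large. The translation vector has coordinate sum zero, so $\mathcal H_F(Y)\le(k+1)a$ and hence $\mathcal H_L(Y)\le H$. Thus $U$ is $\rho$-rich in $L$ with $\rho=13.5D$.

We have $1.4e\rho<51.5D$. The function $t\mapsto(t/A)^t$ is log-convex and equals $2^{-A/2}$ at both $t=A/4$ and $t=A/2$. Therefore
$$\Big(\frac{1.4e\rho k}{\mathcal L}\Big)^k\le\Big(\frac{k+1}A\Big)^k\le4\cdot2^{-A/2}=4\,(\mathrm N\mathfrak p)^{-(\log2)/(103D)} .$$
Since $103/\log2<148.6$, Proposition 7 with $I=\mathrm N\mathfrak p$ gives the theorem for large $\mathrm N\mathfrak p$. ∎

### 4.4. Proof of Theorem 4

Let $D=[K:\mathbb Q]$, and fix a prime $\ell_0>10^4$ that splits completely in $K$. Below, $c_1$ and $\rho$ depend only on $K$. We may assume that $p>\ell_0$ and that $p$ is unramified in $K$. Then $K_{\mathfrak p}$ is the unramified quadratic extension of $\mathbb Q_p$, and $K^+\subset\mathbb Q_p$.

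Take $F\subset\mathbb Q_p$ from Lemma 8, of a degree $d_0$ to be chosen. Inside $K_{\mathfrak p}$ put
$$L=KF,\qquad L^+=K^+F,\qquad d=[L:\mathbb Q].$$
Then $d_0\le d\le Dd_0$. The extension $L/L^+$ is quadratic, and its involution $\sigma$ is induced by that of $K_{\mathfrak p}/\mathbb Q_p$.

Let $V$ and $V^+$ be the sets of places of $L$ and $L^+$ above $\infty$ and $\ell_0$. Let $k$ be the number of places in $V^+$ that split in $L$. Since $\ell_0$ splits completely in $K$, each completion of $L$ above $\ell_0$ equals the corresponding completion of $F$. So $L^+$ has at least $d/4$ primes above $\ell_0$, and they all split in $L$. Hence
$$d/4\le k\le d,\qquad |V|\le2d .$$

The root discriminant of $L$ is at most the product of those of $K$ and $F$. Also $w_L\ll d^2$. By (10) and (11), the lattice $\mathcal M=\operatorname{Log}\mathcal O_V^*$ has Euclidean covolume at most $c_1^d$.

The involution $\sigma$ permutes the coordinates and gives an orthogonal decomposition $\mathbb R_0^V=E^+\oplus E^-$ into eigenspaces, with $\dim E^-=k$. Let $\mathcal M^+\subset\mathcal M\cap E^+$ be the image of the $V^+$-units of $L^+$. It has full rank in $E^+$.

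The natural map $\mathbb R^{V^+}\to\mathbb R^V$ repeats or doubles each coordinate, so it does not decrease lengths. Hence $\operatorname{covol}\mathcal M^+\ge R_{V^+}>1/5$ by (10). If $\operatorname{Log}u\in E^+$, then $2\operatorname{Log}u=\operatorname{Log}(u\,\sigma u)\in\mathcal M^+$. It follows that
$$\operatorname{covol}(\mathcal M\cap E^+)\ge2^{-|V|}/5 .$$

Now let $U=\{u/\sigma u:u\in\mathcal O_V^*\}$. The lattice $\operatorname{Log}U$ is twice the orthogonal projection of $\mathcal M$ to $E^-$. So $U$ has rank $k$, and
$$\operatorname{covol}(\operatorname{Log}U)=2^k\,\frac{\operatorname{covol}\mathcal M}{\operatorname{covol}(\mathcal M\cap E^+)}\le\rho^k$$
for a suitable $\rho\ge1$.

Vectors in $E^-$ are supported on $2k$ coordinates, and the cube $\{y\in E^-:\max|y_w|\le H/(2k)\}$ has volume at least $(H/k)^k$. Blichfeldt's principle shows, as before, that $U$ is $\rho$-rich in $L$.

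Every element of $\langle U,\alpha_1,\dots,\alpha_m\rangle$ has norm $1$ from $K_{\mathfrak p}$ to $\mathbb Q_p$. It is therefore a unit whose residue has order dividing $p+1$. So we may take $I=p+1$ and $\mathcal L=2\log p$.

Let $d_0$ be the largest power of $2$ with $1.4e^2\rho Dd_0\le\mathcal L$. Then
$$d\le\mathcal L,\qquad \frac{1.4e\rho k}{\mathcal L}\le\frac1e,\qquad k\ge\frac{d_0}4\gg_K\log p .$$
Proposition 7 gives the bound $(p+1)e^{-k}\mathcal L^{2m+12}\,\Omega\,(\log B\Omega)^3$, and the theorem follows. ∎

## 5. Large prime factors

Fix $\gamma$ as in Theorem 1 and put $K=\mathbb Q(\gamma)$. Implied constants may now depend on $\gamma$.

**Lemma 9.** *There is $\eta\in(0,1/2]$, depending only on $K$, such that for large $n$ every primitive divisor $\mathfrak p$ of $\gamma^n-1$ satisfies*
$$\operatorname{ord}_{\mathfrak p}(\gamma^n-1)\ll n^{1/2}+p^{1-\eta}(\log n)^3,$$
*where $p$ is the rational prime below $\mathfrak p$. If no positive power of $\gamma$ is conjugate to its inverse, one can take $\eta=1/(149D)$.*

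*Proof.* We have $n\mid\mathrm N\mathfrak p-1$, so $p\nmid n$ and $p>n^{1/D}$. Thus $p$ is large. In particular it is unramified in the Galois closure $\tilde K$ of $K$.

Choose a prime $\mathfrak P$ of $\tilde K$ above $\mathfrak p$, with valuation $v$ and Frobenius automorphism $\sigma$ over $\mathbb Q$. Put $\gamma'=\sigma\gamma$. Then
$$N:=\operatorname{ord}_{\mathfrak p}(\gamma^n-1)=v(\gamma^n-1)=v(\gamma'^n-1).$$

*Suppose first that $\gamma$ and $\gamma'$ are multiplicatively independent.* Their residues lie in a group of order $n$. By the box principle there is $(i,j)\ne(0,0)$ with $|i|,|j|\le\sqrt n$ and
$$\beta=\gamma^i\gamma'^j\equiv1\pmod{\mathfrak P}.$$
Since $p\nmid n$, we have $v(\beta-1)=v(\beta^n-1)\ge N$. As $\beta\ne1$, this gives $N\log p\ll h(\beta-1)\ll\sqrt n$.

*Now suppose that they are dependent.* They have the same non-zero height, so $\gamma'=\zeta\gamma^{\pm1}$ for a root of unity $\zeta\in\tilde K$. Put $\beta=\gamma^{w_{\tilde K}}$ and $K_1=\mathbb Q(\beta)\subset K$. Then $\sigma\beta=\beta^{\pm1}$ and $N\le v(\beta^n-1)$.

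If $\sigma\beta=\beta$, the prime of $K_1$ below $\mathfrak P$ has norm $p$. Theorem 3 gives $N\ll p^{1-1/(149D)}(\log n)^3$.

If $\sigma\beta=\beta^{-1}$, that prime has norm $p^2$ and lies above a prime of norm $p$ in $K_1^+=\mathbb Q(\beta+\beta^{-1})$. The number $\beta$ has norm $1$ over $K_1^+$. Theorem 4 gives $N\ll p^{1-\eta(K_1)}(\log n)^3$. There are only finitely many subfields $K_1$ of $K$, and this last case does not occur under the additional hypothesis. ∎

**Proof of Theorem 1.** We first recall the standard formula
$$\sum_{\mathfrak p\text{ primitive}}\operatorname{ord}_{\mathfrak p}(\gamma^n-1)\log\mathrm N\mathfrak p=D\,h(\gamma)\varphi(n)+O_\varepsilon(n^{\varepsilon}).\tag{12}$$

To prove it, let $w$ be an infinite place of $K$, or one of the finitely many finite places with $\|\gamma\|_w\neq1$. Then
$$\log\|\gamma^j-1\|_w=j\log^+\|\gamma\|_w+O(\log2j).$$
This is clear if $\|\gamma\|_w\ne1$, and otherwise follows from Baker's theorem [BW]. Möbius inversion gives, for the cyclotomic polynomial $\Phi_n$,
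$$\log\|\Phi_n(\gamma)\|_w=\varphi(n)\log^+\|\gamma\|_w+O_\varepsilon(n^\varepsilon).$$

At every other place $\mathfrak p$, the number $\gamma$ is a unit. If $\mathfrak p$ is primitive, then $\operatorname{ord}_{\mathfrak p}\Phi_n(\gamma)=\operatorname{ord}_{\mathfrak p}(\gamma^n-1)$. If it is not, then $0\le\operatorname{ord}_{\mathfrak p}\Phi_n(\gamma)\le\operatorname{ord}_{\mathfrak p}n$ for $n\ge2^{D+1}$, by a lemma of Schinzel ([Sc, Lemma 4]; see [BHL, Proposition 2.3]). The product formula now gives (12).

Let $\eta$ be as in Lemma 9. Suppose that every primitive divisor lies above a prime $p\le n^{1+\eta/2}$. Each such $p$ satisfies $p^f\equiv1\pmod n$ for some $f\le D$.

The congruence $x^f\equiv1\pmod n$ has at most $2f^{\omega(n)}=n^{o(1)}$ solutions modulo $n$, where $\omega(n)$ is the number of distinct prime factors of $n$. Hence there are at most $n^{\eta/2+o(1)}$ primitive divisors. By Lemma 9, the left side of (12) is at most
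$$n^{\eta/2+(1+\eta/2)(1-\eta)+o(1)}=n^{1-\eta^2/2+o(1)} .$$
The right side is $n^{1-o(1)}$, which is a contradiction for large $n$.

So the theorem holds with $\delta=\eta/2$. Under the additional hypothesis this equals $1/(298D)$, which exceeds $1/(300D)$. ∎

**Proof of Corollary 2.** For part 1, apply Theorem 1 to $\gamma=a/b$. For part 3, apply it to $\gamma=\alpha/\beta$. For large $n$ the prime obtained is coprime to $\alpha\beta(\alpha^2-\beta^2)$, and so it divides $u_n$.

For part 2, Weil's theorem gives $\#A(\mathbb F_{q^n})=\prod_{i=1}^{2g}(1-\pi_i^n)$. Each $\pi_i$ is an algebraic integer of degree at most $2g$, and all its conjugates have modulus $\sqrt q>1$. So no positive power of $\pi_1$ is conjugate to its inverse. Apply Theorem 1 to $\gamma=\pi_1$.

For part 4, let $K=\mathbb Q(\alpha)$, which equals $\mathbb Q(\alpha/\beta)$ by non-degeneracy. Put $\xi_n=(-a/b)(\alpha/\beta)^n$, so that $u_n=-b\beta^n(\xi_n-1)$. For large $n$ we have $\xi_n\ne1$ and
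$$\sum_w\log^+\|\xi_n-1\|_w^{-1}=[K:\mathbb Q]\,h(\xi_n-1)\gg n .$$
Any fixed finite set of places contributes $O(\log n)$ to this sum, by [BW] and [Yu1].

If $K$ is quadratic, then $-a/b$ and $\alpha/\beta$ have norm $1$. So at each prime $\mathfrak p$ above a large $p$, either Theorem 3 or Theorem 4 gives $\operatorname{ord}_{\mathfrak p}(\xi_n-1)\ll p^{1-\eta}(\log n)^3$, with $\eta=\eta(K)>0$. Only primes $p\mid u_n$ contribute. If $P(u_n)\le n$, we conclude that
$$n\ll P(u_n)^{2-\eta}(\log n)^4 .$$
Hence $P(u_n)>n^{1/2+\eta/4}$ for large $n$. ∎
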